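\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb, amsmath, amsthm, mathrsfs, enumerate, hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sC}{\mathscr C}
\newcommand{\one}{\mathbf 1}
\newcommand{\bq}{\mathbf q}
\newcommand{\bt}{\mathbf t}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\Mbar}{\overline{\mathcal M}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Frac}{Frac}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

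\begin{document}

\title[The BCOV Feynman Rule without Positivity]{The BCOV Feynman Rule for Arbitrary Calabi--Yau Complete Intersections in Toric Stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Feynman rule of Bershadsky--Cecotti--Ooguri--Vafa, in all genera, for every Calabi--Yau threefold orbifold that is birational to a general complete intersection in a torus. This includes complete intersections of any codimension in toric stacks, with no convexity or nefness hypothesis and with no mirror family given. Along all monodromy-invariant K\"ahler moduli, twisted or not, the holomorphic ambiguities are rational functions on a single algebraic variety. Finite generation and the holomorphic anomaly equation follow.

The proof has two geometric steps. The factor of Gromov--Witten theory that contains the holomorphic three-form is shown to be a birational invariant in all genera. A birational model of the threefold is then realized as a torus-fixed component of a Fano orbifold.
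\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact Calabi--Yau threefold, and let $F_g$ be its genus-$g$ Gromov--Witten potential. Bershadsky, Cecotti, Ooguri and Vafa \cite{BCOV} predicted that finitely many series, the propagators, account for all the transcendence of the $F_g$. A sum over stable graphs, with the $F_g$ at the vertices and the propagators on the edges, should be a rational function on the moduli space of the mirror. For the quintic this is a theorem of Chang, Guo and Li \cite{CGL1, CGL2}.

For complete intersections in toric stacks, even genus zero is delicate, because the defining bundle is seldom convex. Janda, Sultani and Zhou \cite{JSZ} computed the genus-zero invariants of Calabi--Yau threefold complete intersections in weighted projective stacks, with insertions in a subring that they call admissible. In a general toric stack the defining bundle need not be nef, and there need not be a nef partition from which to build a mirror.

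We show that the structure predicted by BCOV holds for all of these targets. We do not work with the given embedding of $X$. Instead, we prove that the structure depends only on the birational class of $X$, and we pass to a model that is far from Calabi--Yau but has a much better embedding.

\subsection{Summary and Main Results}

A \emph{CY3 orbifold} is a smooth connected proper three-dimensional Deligne--Mumford stack $X$ with projective coarse space, trivial generic isotropy, $K_X\cong\cO_X$ and $H^1(\cO_X)=0$.

Fix finite sets $\Delta_1,\dots,\Delta_c\subset\ZZ^{c+3}$, and consider the Laurent polynomials $f_j=\sum_{m\in\Delta_j}a_{j,m}x^m$. Let $\mathsf P$ be a dense open subset of the space of coefficients $a_{j,m}$. We say that $X$ is \emph{of toric type} if it is a general fiber of a smooth family of CY3 orbifolds over $\mathsf P$ which is birational over $\mathsf P$ to
\[
\{f_1=\dots=f_c=0\}\subset(\CC^*)^{c+3}\times\mathsf P .
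\]
This holds whenever $X$ is cut out of a toric stack by a general section of a sum of line bundles and is not contained in the toric boundary.

Let $\cH^2\subset H^2_{\CR}(X)$ be the subspace fixed by the monodromy of this family, and set
\[
h=\dim H^2_{\CR}(X),\qquad \rho=\dim\cH^2 .
\]
The space $\cH^2$ contains all ambient classes of degree two. In a weighted projective stack, it is the degree two part of the admissible state space \cite[Section~3.1]{JSZ}.

For $t\in H^2_{\CR}(X)$, put $F_g(t)=\sum_{\beta,n}\frac{Q^\beta}{n!}\langle t,\dots,t\rangle_{g,n,\beta}$, where $Q^\beta$ records the degrees of $\beta$ on invariant divisor classes. Let $L=H^2_{\CR}(X)\oplus\CC e_0$. For $2g-2+n>0$, the \emph{BCOV vertex} $C_{g,n}$ is the following symmetric $n$-linear form on $L$. On $H^2_{\CR}(X)$ it is the $n$-th derivative of $F_g$, evaluated at $t\in\cH^2$. The remaining values are given by
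\[
C_{g,n+1}(\dots,e_0)=(2g-2+n)\,C_{g,n}(\dots),\qquad C_{1,1}(e_0)=\frac{\chi}{24}-1,
\]
where $\chi$ is the Euler characteristic of $H^*_{\CR}(X)$. Let $\FF$ be the field generated over $\CC$ by the components of all the $C_{g,n}$.

Let $G$ be the algebraic group of triples $\gamma=(\varpi,J,S)$, where $\varpi$ is a nonzero scalar, $J\in GL(L)$ fixes $e_0$, and $S\in\operatorname{Sym}^2L$. It acts on collections of forms by
\begin{equation}\label{eq:feynman}
(\gamma C)_{g,n}(v_1,\dots,v_n)=\varpi^{2-2g}\sum_{\mathsf G}\frac{1}{|\Aut\mathsf G|}\Cont_{\mathsf G}(C,S)(Jv_1,\dots,Jv_n).
\end{equation}
Here $\mathsf G$ runs over stable graphs of genus $g$ with $n$ legs, and $\Cont_{\mathsf G}$ contracts the forms $C$ at the vertices with a copy of $S$ on each edge. In the language of \cite{BCOV}, $\varpi$ is the normalization given by the fundamental period, $S$ collects the propagators, and $(\gamma C)_{g,0}$ is the holomorphic ambiguity.

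\begin{theorem}[Feynman rule]\label{thm:main}
Let $X$ be a CY3 orbifold of toric type.
\begin{enumerate}[(1)]
\item The field $\FF$ is finitely generated over $\CC$, of transcendence degree at most
\[
\rho+\dim G=\rho+\tfrac12(3h^2+5h+4).
\]
\item There is an element $\gamma\in G$, defined over a finite extension of $\FF$, such that the components of $(\gamma C)_{g,n}$, for all $g$ and $n$ together, generate a finitely generated field $K$ of transcendence degree at most $\rho$ over $\CC$.
\end{enumerate}
\end{theorem}

Thus all the ambiguities are rational functions on one variety of dimension at most $\rho$. Inverting \eqref{eq:feynman} gives the polynomial structure of \cite{YY, AL}.

\begin{corollary}\label{cor:hae}
Write $\gamma^{-1}=(\varpi',J',S')$. There are forms $P_{g,n}$ on $L$ with coefficients in the polynomial ring $K[S^{ab}]$, of degree at most $3g-3+n$, such that $C_{g,n}=\varpi'^{\,2-2g}P_{g,n}(S')\circ J'$. For $g\ge2$ they satisfy the holomorphic anomaly equation
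\[
dP_{g,0}=\frac12\sum_{a,b=0}^h\Big(P_{g-1,2}(e_a,e_b)+\sum_{j=1}^{g-1}P_{j,1}(e_a)P_{g-j,1}(e_b)\Big)\,dS^{ab},
\]
where $e_0,\dots,e_h$ is a basis of $L$ and $d$ is $K$-linear.
\end{corollary}

We call $X$ \emph{nondegenerate} if its periods $1,\ t^i,\ \partial_iF_0,\ 2F_0-\sum t^i\partial_iF_0$, for $1\le i\le h$, satisfy no homogeneous quadratic relation. In this case genus zero decides which propagators work.

\begin{theorem}\label{thm:genus0}
Let $X$ be nondegenerate and of toric type. Then $K$ has transcendence degree $\rho$, and $\FF$ is a finite extension of the field generated by the genus-zero vertices. Moreover, let $\gamma'\in G$ be defined over any extension of $\FF$, and let $K'\supset\CC$ be a subfield containing the components of all $(\gamma'C)_{0,n}$. Then the components of all $(\gamma'C)_{g,n}$ lie in one finite extension of $K'$.
\end{theorem}

The proofs go as follows. For a blow-up or root construction $Y'\to Y$, the theories of $Y$ and $Y'$ are both factors of the equivariant theory of a master space. We show that the two subfactors containing the holomorphic three-form are Galois conjugate. Hence the theory of $X$ is a factor of the theory of every birational model. One such model is a fixed component of a Fano orbifold $W$, built from the conic bundles $x_jy_j=f_j$ by taking roots of high order. The invariants of $W$ are polynomial in the Novikov variables and in the twisted classes of age less than one. When the roots have high enough order, these classes account for all the invariant moduli of $X$.

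\subsection{Scope}

We do not identify $K$ with the function field of a mirror family, and we do not bound the poles of the ambiguities. For the quintic, \cite{CGL2} is more precise on both points. The vertices include derivatives in every direction of $H^2_{\CR}(X)$, but they are evaluated only on $\cH^2$. Nothing is claimed about Calabi--Yau threefolds that are not of toric type.

\subsection{Related Works}

Besides \cite{CGL1, CGL2}, the quintic was treated by Guo, Janda and Ruan \cite{GJR} using logarithmic methods. Lei \cite{Lei} extended the approach of Chang--Guo--Li to the smooth hypersurfaces in weighted $\PP^4$. The all-genus Landau--Ginzburg/Calabi--Yau correspondence for Fermat hypersurfaces is proved in \cite{Fermat}. For the non-compact toric Calabi--Yau $3$-orbifolds, the anomaly equations are proved in \cite{FLYZ}. The formulation through the group $G$ follows Alim, Movasati, Scheidegger and Yau \cite{AMSY}, and is close to the Fock sheaf of Coates and Iritani \cite{CI}.

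Several ideas below come from earlier work. Placing $X$ in the fixed locus of an auxiliary theory with polynomial invariants is the strategy of \cite{CGL1}. Lemma~\ref{lem:minus-one} is an infinitesimal form of \cite[Theorem~3]{CGL2}. Fano varieties whose derived categories contain that of a complete intersection were constructed in \cite{KKLL}. The localization formula of Section~\ref{sec:loc} is due to Givental \cite{Gi} for isolated fixed points, and to Coates, Givental and Tseng \cite{CGT} for toric bundles. Iritani \cite{Ir} used the same master space to decompose the quantum cohomology of a blow-up, and Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY} turned the factors into birational invariants. Their results are in genus zero. Our Galois argument replaces Iritani's Fourier transform and applies in all genera.

\subsection*{Plan of the Paper}
Section~\ref{sec:prelim} collects what we need about cohomological field theories. Section~\ref{sec:bir} proves birational invariance, and Section~\ref{sec:host} constructs the Fano orbifold. Section~\ref{sec:rule} deduces the main results. Section~\ref{sec:ex} applies them to the examples of \cite{JSZ}.

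\subsection*{Conventions and Notation}
All targets are smooth proper Deligne--Mumford stacks with projective coarse spaces, and their Gromov--Witten theory is that of \cite{AGV}. Cohomology has complex coefficients, and $\psi$-classes are those of the coarse curves. From now on, the \emph{degree} of a class is half its Chen--Ruan degree, and $\deg z=1$. Embeddings, automorphisms and derivations of coefficient rings are $\CC$-linear. They are not assumed to be continuous.

\section{Preliminaries}\label{sec:prelim}

\subsection{Theories}

Fix a group $\Gamma$. A \emph{theory} over a $\CC$-algebra is a cohomological field theory with unit $\Omega$, in the sense of \cite{PPZ}, on a finite free $\ZZ/2$-graded module $(V,\eta,\one)$. It comes with an action of $\Gamma$ on $V$ that preserves $\eta$, $\one$ and the genus-zero classes. The invariants $V^\Gamma$ will always be even. They form a commutative algebra under the quantum product $\star$. All linear maps between state spaces are required to be $\Gamma$-equivariant.

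The potential of $\Omega$ is
\[
\cA=\exp\sum_g\hbar^{g-1}\cF_g,\qquad \cF_g=\sum_n\frac1{n!}\int_{\Mbar_{g,n}}\Omega_{g,n}(\bt(\psi_1),\dots,\bt(\psi_n)).
\]
We view it as a formal function of $\bq=\bt-z\one\in V[[z]]$ near $-z\one$. We recall two operations from \cite{Gi} and \cite[Section~2]{PPZ}.

The \emph{translation} by $T\in V^\Gamma[[z]]$ is
\[
(T\Omega)_{g,n}=\sum_m\frac1{m!}\pi_*\Omega_{g,n+m}(\dots,T(\psi_{n+1}),\dots,T(\psi_{n+m})).
\]
Over a complete local ring, we call it \emph{convergent} if the terms tend to zero. For $T=\tau\in V^\Gamma$ we get the \emph{shift} $\Omega_\tau$. For $T=z(\one-u)$ with $u$ invertible, we get the \emph{rescaling} $\Omega^u$. It has unit $u$ and product $a\star b\star u^{-1}$, and its potential is $\cA$ expanded at $-zu$. For a nonzero scalar $u$ we set $\Omega^u_{g,n}=u^{2-2g-n}\Omega_{g,n}$, in agreement with the dilaton equation.

A series $R(z)\colon V\to V'[[z]]$ is \emph{symplectic} if it is invertible and $R^*(-z)R(z)=1$. The \emph{$R$-matrix action} gives a theory $R\Omega$ with unit $\one'=R(0)\one$ and potential $\widehat R\cA$. It is a sum over stable graphs with $R^{-1}(\psi)$ on the legs, the translation of $\Omega$ by $z(\one-R^{-1}\one')$ at the vertices, and
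\[
\frac{\eta^{-1}-(R^{-1}(\psi)\otimes R^{-1}(\psi'))\,\eta'^{-1}}{\psi+\psi'}
\]
on the edges. This sum is finite, and the action commutes with rescaling.

Infinitesimally, a series $r(z)$ with $r^*(-z)+r(z)=0$ acts by
\begin{equation}\label{eq:rhat}
\widehat r=-\partial_{r\bq}+\frac\hbar2\partial_E^2,\qquad (z+w)E(z,w)=(r(z)\otimes1+1\otimes r(w))\,\eta^{-1}.
\end{equation}
We also allow a simple pole, with $\widehat{b/z}=-\partial_{[b\bq/z]_+}-\eta(bq_0,q_0)/2\hbar$. Then $\widehat R\,\widehat r\,\widehat R^{-1}$ and $\widehat{RrR^{-1}}$ differ by a scalar. The string equation is $\widehat{1/z}\,\cA=0$. Writing $\nabla_a$ for the derivative of the shift in the direction $a$, we have
\begin{equation}\label{eq:nabla}
\nabla_a\cA=\big(\widehat{a\star/z}+\text{scalar}\big)\cA ;
\end{equation}
see \cite{Gi} or \cite[Section~2]{CGT}. Scalars are always independent of $\hbar$.

\subsection{Graph Sums}\label{sec:graphs}

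The next lemma lets us recognize an $R$-matrix action without computing the edges.

\begin{lemma}\label{lem:recognize}
Let $\Omega$ and $\Omega'$ be theories. Suppose that $\Omega'$ is a sum over stable graphs with a convergent translation $T\Omega$ at the vertices, an invertible series $\Phi(\psi)$ on the legs, and a symmetric bivector $E(\psi,\psi')$ on the edges. Assume that $T=z(\one-u)+O(z^2)$ with $u$ invertible. Then $R=\Phi^{-1}$ is symplectic and $\Omega'=R\Omega^u$.
\end{lemma}

\begin{proof}
Restrict the graph sum to a boundary divisor $\Mbar_{0,n}\times\Mbar_{0,n}$. Since $T\Omega$ satisfies the splitting axiom, the result is a pair of graph sums joined by $\eta^{-1}-(\psi+\psi')E$. By the splitting axiom for $\Omega'$, it is also the same pair joined by $(\Phi(\psi)\otimes\Phi(\psi'))\eta'^{-1}$.

Consider the lowest homogeneous term, in $\psi$ and $\psi'$, of the difference of these two bivectors. It vanishes after contraction on both sides with the $H^0$-part of $T\Omega$, which is a unital Frobenius algebra. Taking $n$ large, we see that this term is zero. So the bivectors agree. Hence $R$ is symplectic and $E$ is its edge term.

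The potential of $\Omega'$ is therefore $\widehat R\cA$ with its argument translated by some $w\in zV'[[z]]$. Both potentials satisfy the string equation, so the genus-zero potential of $\Omega'$ is annihilated by $\partial_{w/z}$. Let $w_kz^k$ be the lowest term of $w/z$. The correlator of $w/z,v,\one',\dots,\one'$ on $\Mbar_{0,k+3}$ equals $\eta'(w_k,v)$. Hence $w=0$.
\end{proof}

We will meet graph sums of a more general shape. Their vertices may be unstable, and may carry any number of extra markings with a fixed insertion, which are then forgotten. For a Gromov--Witten theory, their $\psi$-classes may be those of the spaces of stable maps.

These reduce to Lemma~\ref{lem:recognize} in the standard way. Stabilizing the graph collects the unstable trees into new leg and edge terms and a new extra insertion $\epsilon(z)$. The ancestor--descendant relation \cite{KM}, \cite[Appendix~2]{CG} then rewrites a stable vertex with insertions $v_i(z)$ as
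\begin{equation}\label{eq:KM}
(T\Omega_\tau)\big([S_\tau v_1]_+(\psi_1),\dots,[S_\tau v_n]_+(\psi_n)\big),\qquad T=[S_\tau\epsilon]_+-\tau .
\end{equation}
Here $S_\tau=1+O(1/z)$ is the genus-zero two-point operator, and $\tau$ is determined by $T(0)=0$. The relation is proved by comparing $\psi$-classes, so it holds for classes on $\Mbar_{g,n}$. Everything converges when the coefficients of $z^0$ and $z^1$ in $\epsilon$ are topologically nilpotent.

A shift of $R\Omega$ is a graph sum of this shape. We obtain the following.

\begin{lemma}\label{lem:shift}
For a formal invariant parameter $\theta$, we have $(R\Omega)_\theta=R_\theta(\Omega_\sigma)^u$, where $R_\theta=R+O(\theta)$, $u=\one+O(\theta)$ and $\sigma=R(0)^{-1}\theta+O(\theta^2)$. \qed
\end{lemma}

\subsection{Factors}

Let $e\in V^\Gamma$ be an idempotent. We say that $\Omega'$ is a \emph{factor of $\Omega$ at $e$} if $\Omega=R(\Omega'\oplus\Omega'')$, where $R(0)$ takes the unit of $\Omega'$ to $e$.

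\begin{lemma}\label{lem:factor}
Let $\Omega$ and $e$ be defined over a local domain $\Lambda$, possibly a field.
\begin{enumerate}[(1)]
\item A factor at $e$ is unique up to the $R$-matrix action.
\item If a factor at $e$ exists over a field containing $\Lambda$, then one exists over $\Lambda$.
\item If $\Omega=\Omega_1\oplus\Omega_2$ and $e\in V_1$, then a factor of $\Omega$ at $e$ is a factor of $\Omega_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $V=V'\oplus V''$ with $V'=e\star V$, and let $e''=\one-e$. We may assume that $R(0)=1$. Working order by order, we write $R$ as $\exp(r)$ times a block-diagonal symplectic series, where $r=\sum_{k\ge1}r_kz^k$ is off-diagonal. Thus a factor exists if and only if $\exp(-r)\Omega$ is a direct sum for some such $r$.

For $v'\in V'$ and $v''\in V''$, we must then have
\begin{equation}\label{eq:recursion}
\int_{\Mbar_{0,k+3}}(\exp(-r)\Omega)(v',v'',e'',\dots,e'')=0 .
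\end{equation}
By dimension, no $r_j$ with $j>k$ occurs here. A term containing $r_k$ contains no other $r_j$, and involves only the $H^0$-part of $\Omega$, which is a direct sum. Such a term vanishes unless $r_k$ sits on the first leg, because otherwise the vertex carrying $v'$ also has an input from $V''$. So \eqref{eq:recursion} expresses $\eta(r_kv',v'')$ as a polynomial in $r_1,\dots,r_{k-1}$ and the correlators of $\Omega$. The other block of $r_k$ is determined by the symplectic condition. Hence $r$ is unique and is defined over $\Lambda$. This proves (1) and (2).

For (3), suppose that $r_1,\dots,r_{k-1}$ lie in $\End V_1$. Their action preserves the direct sum $\Omega_1\oplus\Omega_2$. So \eqref{eq:recursion} with $v''\in V_2$ gives $\eta(r_kv',v'')=0$, and $r_k$ lies in $\End V_1$ as well.
\end{proof}

\subsection{Rigidity}

Fix an algebraically closed field $\KK\supset\CC$ of cardinality greater than that of $\CC$. All coefficient rings used below are domains of the same cardinality as $\CC$. They embed in $\KK$, and any two embeddings differ by an automorphism of $\KK$.

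\begin{definition}
A theory over $\KK$ is \emph{rigid} if every derivation $\delta$ of $\KK$ extends to a derivation of $V$, compatible with $\eta$ and $\Gamma$, such that
\[
\delta\cA=(\widehat r+\text{scalar})\,\cA
\]
for some infinitesimally symplectic $r\in z^{-1}\End_\Gamma(V)[[z]]$.
\end{definition}

Two extensions of $\delta$ differ by a term that can be absorbed in the constant coefficient of $r$. Rigidity is preserved by automorphisms of $\KK$. It is also preserved by the $R$-matrix action, which replaces $r$ by $RrR^{-1}+\delta R\,R^{-1}$.

\begin{lemma}\label{lem:rigid-factor}
A factor of a rigid theory is rigid.
\end{lemma}

\begin{proof}
We may assume that $\cA=\cA'\cA''$, and that $\delta$ preserves $V'$ and $V''$. Let $\mathcal L'$ and $\mathcal L''$ be the Lagrangian cones of the summands, that is, the graphs of $d\cF_0'$ and $d\cF_0''$. In genus zero, rigidity says that the quadratic Hamiltonian of $r$, restricted to $\mathcal L'\times\mathcal L''$, is the sum of a function on $\mathcal L'$ and a function on $\mathcal L''$. So its mixed second derivatives vanish.

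By the string equation, $e^{s/z}V'[[z]]$ is a tangent space of $\mathcal L'$ for a formal parameter $s$. Therefore $r\,e^{s/z}V'[[z]]$ is symplectically orthogonal to $V''[[z]]$. Expanding in $s$ shows that $r$ is block diagonal, say $r=r'\oplus r''$.

It follows that $(\delta\cA'-\widehat{r'}\cA')/\cA'$ is independent of $\bq$. By the dilaton equation, its coefficient of $\hbar^{g-1}$ is homogeneous of degree $2-2g$ in $\bq$. So only the term with $g=1$ can be nonzero.
\end{proof}

\section{Birational Invariance}\label{sec:bir}

\subsection{The Calabi--Yau Factor}

Every stack considered from now on will be a fiber of a smooth family over $\mathsf P$. We shrink $\mathsf P$ as needed, which does not change any monodromy group. Let $\Gamma$ be the free product of $\pi_1(\mathsf P)$ with a circle. The circle acts on $H^{p,q}$ of the inertia stack with weight $p-q$. The group $\Gamma$ preserves genus-zero Gromov--Witten classes, since virtual classes are algebraic and deformation invariant.

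For such a stack $Y$, let $\Omega^Y$ be its Gromov--Witten theory shifted by a formal parameter $\tau\in H^*_{\CR}(Y)^\Gamma$. It is a theory over $\CC[[Q,\tau]]$, where $Q^\beta$ records degrees on invariant divisor classes.

The state space of $X$ lives in degrees $0,1,\frac32,2,3$, and degree $0$ is spanned by $\one$. By the dimension and unit axioms, $\Omega^X$ depends only on the component $t\in\cH^2$ of $\tau$. The class $\Omega^X_{g,n}(v_1,\dots,v_n)$ has degree $3g-3+\sum\deg v_i$.

Let $\ell(u)$ be the coefficient of $\one$ in $u$. If $\ell(u)=1$, the sum defining $(\Omega^X)^u$ is finite by degree. So $(\Omega^X)^u$ is a rational function of $u$, regular where $\ell(u)\ne0$. Likewise, each Taylor coefficient of $d\cF_g$ in $q_0,q_2,q_3,\dots$ is a polynomial in $q_1$ and $\ell(q_1)^{-1}$.

\begin{definition}
Let $\sC$ be the class of theories over $\KK$ of the form $R(\Omega^X)^u$, where $\ell(u)\ne0$ and the coefficient ring of $\Omega^X$ is embedded in $\KK$ in any way.
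\end{definition}

The class $\sC$ is stable under the $R$-matrix action, under rescaling and under $\Aut\KK$. So having a factor in $\sC$ does not depend on the embedding of a coefficient ring. Rigidity is an identity between rational functions of $q_1$. Hence if one member of $\sC$ is rigid, they all are.

The algebra $V^\Gamma$ of a member of $\sC$ is local, of dimension
\[
d_X=\dim H^*_{\CR}(X)^\Gamma .
\]
Thus a factor in $\sC$ sits at a primitive idempotent.

\begin{lemma}\label{lem:rescale}
Let $\Omega^u$ be a convergent rescaling of a theory over a complete local domain $\Lambda$. Then $\Omega$ has a factor in $\sC$ on a given summand of $V\otimes\KK$ if and only if $\Omega^u$ does.
\end{lemma}

\begin{proof}
Regard the classes of $\Omega^{\one-w}$ as power series in $w$. Suppose that $R^{-1}\Omega=\Omega'\oplus\Omega''$ with $\Omega'\in\sC$. Then $R^{-1}\Omega^{\one-w}$ is a direct sum, whose first summand is a known rational function of $w$. These statements are polynomial identities among the series above, with coefficients in $\KK[w]$. Expanding the coefficients in a basis of $\KK$ over $\Frac\Lambda$ and clearing denominators, we get identities over $\Lambda$. In these we may substitute $w=\one-u$. The converse follows because $\Omega$ is a convergent rescaling of $\Omega^u$.
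\end{proof}

\subsection{Localization}\label{sec:loc}

Let $M$ carry a $\CC^*$-action. We write $\Omega^M$ for its equivariant theory, with the equivariant parameter set to $1$, shifted by a formal invariant class $\theta$. Write the fixed locus as $\bigsqcup Y_i$, where each $Y_i$ is a monodromy orbit of components. Restriction identifies the state space with $\bigoplus H^*_{\CR}(Y_i)$. The summands are ideals modulo $(Q,\theta)$, and we let $e_{Y_i}$ be the lifts of their idempotents to $\CC[[Q,\theta]]$.

\begin{proposition}\label{prop:loc}
Let $Y$ be one of the $Y_i$. Assume that every invariant divisor class on $Y$ extends to an invariant divisor class on $M$. Then $\Omega^Y$ has a factor in $\sC$ if and only if $\Omega^M$ has a factor in $\sC$ at an idempotent $e$ with $e\star e_Y=e$.
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{eq:loc}
\Omega^M=R\Big(\bigoplus_i\big(\Omega^{Y_i}|_{\tau=\tau_i(Q,\theta)}\big)^{u_i}\Big),
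\end{equation}
after multiplying the Novikov variables of $Y_i$ by nonzero constants. Here each rescaling is a scalar one followed by a convergent one.

Apply virtual localization \cite{GP, Liu}. A component of a fixed stable map that does not land in the fixed locus covers an orbit closure. It has at most two special points, so it is contracted in $\Mbar_{g,n}$. Call a \emph{vertex} a maximal connected subcurve that lands in the fixed locus and is not contracted. The rest of the curve consists of pieces of genus zero. A piece either joins two points of the vertices, or joins a vertex to one of the $n$ markings, or hangs from a vertex and carries only $\theta$-markings.

The nodes that attach these pieces have nonzero weight. So they persist on the fixed locus, and the obstruction theory splits along them as in \cite[Section~3]{CGT}. Sum over the pieces of each kind, including the factors that smooth the attaching nodes. This expresses $\Omega^M$ as a sum over stable graphs. The vertices are descendant classes of the $Y_i$, twisted by $e(R\pi_*f^*N)^{-1}$, where $N$ is the normal bundle. Modulo $Q$, the edges vanish, the legs are given by restriction, and the extra insertion is $\theta|_{Y_i}$. We need no further description of the pieces.

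Next we remove the twist. Let $N_w$ be the summand of $N$ of weight $w$, and put $\mathcal N_w=R\pi_*f^*N_w$. The twist is the value at $s=1$ of
\[
\prod_w w^{-\operatorname{rk}\mathcal N_w}\cdot\exp\sum_{w}\sum_{k\ge1}(k-1)!\,(-s/w)^k\operatorname{ch}_k(\mathcal N_w).
\]
By Riemann--Roch, the first factor rescales the Novikov variables, the sectors and the unit by constants. By Tseng's formula for $\operatorname{ch}_k(\mathcal N_w)$ \cite{Ts}, the second factor is a graph sum of the general shape described in Section~\ref{sec:graphs}. Its own extra insertions lie in the untwisted sector and have degree at least $2$. We apply \eqref{eq:KM} with $s$ formal. By homogeneity, the coefficient of each monomial in $Q$, $\theta$ and $z$ is polynomial in $s$, so we may then set $s=1$. Lemma~\ref{lem:recognize} now gives \eqref{eq:loc}.

Modulo $Q$, each power of $s$ raises the degree. It follows that $\tau_i(0,0)$ is untwisted of degree at least $2$, and that $\partial\tau_i/\partial\theta$ at the origin maps onto $H^*_{\CR}(Y_i)^\Gamma$. It also follows that, up to a scalar, $u_i(0,0)-\one$ is untwisted of positive degree. So the rescalings converge, by dimension.

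At each order in the other variables, $\Omega^Y$ is polynomial in the untwisted components of $\tau$ of degree at least $2$. On the ring of series with this property, the substitution in \eqref{eq:loc} is injective. Indeed, curve classes of $Y$ inject by our hypothesis, and the components of $\tau_i-\tau_i(0,0)$ are part of a coordinate system over $\CC[[Q]]$. So the factor of $\Omega^M$ at $e_Y$ is a rescaling of $\Omega^Y$, for some embedding of its coefficients. The proposition follows from Lemma~\ref{lem:factor}(3) and Lemma~\ref{lem:rescale}.
\end{proof}

\subsection{Galois Conjugation}

\begin{proposition}\label{prop:step}
Let $Y$ be birational to $X$. Let $Y'\to Y$ be the blow-up along a smooth center $Z$, or the $r$-th root along a smooth divisor $Z$. Then $\Omega^Y$ has a factor in $\sC$ if and only if $\Omega^{Y'}$ does.
\end{proposition}

\begin{proof}
Let $M$ be the stack-theoretic weighted blow-up of $Y\times\PP^1$ along $Z\times\{0\}$. We give weight $1$ to the coordinate of $\PP^1$. We give weight $1$ to the ideal of $Z$ in the first case, and weight $r$ in the second. The action on $\PP^1$ lifts to $M$. The fixed locus consists of $Y=Y\times\{\infty\}$, the strict transform $Y'$ of $Y\times\{0\}$, and a copy of $Z$. Both $Y$ and $Y'$ satisfy the hypothesis of Proposition~\ref{prop:loc}.

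Let $V_3$ be the part of the state space of $M$ on which the circle in $\Gamma$ has weight $3$. The center $Z$ and the twisted sectors of $Y$ and $Y'$ have dimension at most two. So $V_3$ has rank two, and it is the sum of the lines $e_Y\star V_3$ and $e_{Y'}\star V_3$. Over $\KK$, each line lies in the summand of a unique primitive idempotent of $V^\Gamma$. A factor in $\sC$ contains one of these lines. By Proposition~\ref{prop:loc}, it suffices to find an automorphism of $\KK$ that fixes $\Omega^M$ and exchanges the two lines.

Let $x$ be the equivariant class of $Y\times\{\infty\}$. The two lines are eigenlines of $x\star$. Let $\mathsf d\in\CC[[Q,\theta]]$ be the discriminant of $x\star$ on $V_3$. The space $V_3$ has basis $\alpha,\alpha x$, where $\alpha$ is pulled back from a generator of $H^{3,0}(Y)$.

Set $\theta=0$, and keep only the curve classes contracted by $M\to Y$. Then $\alpha$ and $\bar\alpha$ may be moved between markings. Their product is a nonzero multiple of the class of a general fiber of $M\to Y$. So $x\star$ acts on $V_3$ as it does in the equivariant quantum cohomology of $\PP^1$. These terms of $\mathsf d$ therefore add up to $1+4Q^{\mathsf f}$, where $\mathsf f$ is the class of the fiber.

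Equivariant integrals over a proper stack vanish when the degree of the integrand is less than the virtual dimension. Hence there is a constant $b$ such that all coefficients of $\Omega^M$ lie in the ring
\[
\Lambda^\flat=\Big\{\sum a_{\beta,m}Q^\beta\theta^m\ :\ c_1(M)\cdot\beta-b|m|\text{ is bounded above on the support}\Big\}.
\]
Let $\omega$ and $\omega_Y$ be invariant ample classes on $M$ and $Y$, and put $\kappa=\frac12\,\omega\cdot\mathsf f$. For $k>\kappa b$, define
\[
v(Q^\beta\theta^m)=(\omega+k\omega_Y-\kappa c_1(M))\cdot\beta+k|m| .
\]
On the support of an element of $\Lambda^\flat$, we have $v\ge\omega\cdot\beta+k\omega_Y\cdot\beta+(k-\kappa b)|m|-\text{const}$. So every nonzero element has an initial form, which is a finite sum, and initial forms are multiplicative.

We have $v(Q^{\mathsf f})=0$. For $k$ large, every term of $\mathsf d$ with $m\ne0$ or $\omega_Y\cdot\beta>0$ has $v>0$. Thus the initial form of $\mathsf d$ is $1+4Q^{\mathsf f}$, which is not the square of a rational function. It follows that $\mathsf d$ is not a square in $\Frac\Lambda^\flat$. The conjugation $\sqrt{\mathsf d}\mapsto-\sqrt{\mathsf d}$ extends to an automorphism of $\KK$ over $\Lambda^\flat$. This automorphism fixes $\Omega^M$ and exchanges the eigenlines.
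\end{proof}

\begin{theorem}\label{thm:bir}
If $Y$ is birational to $X$ over $\mathsf P$, then $\Omega^Y$ has a factor in $\sC$.
\end{theorem}

\begin{proof}
We work over the function field of $\mathsf P$. By destackification, a sequence of smooth blow-ups and roots turns any orbifold into a root stack of a smooth variety along a simple normal crossings divisor. This is \cite[Theorem~1.2]{Be} for abelian isotropy, and \cite{BR} in general. The smooth varieties obtained from $X$ and $Y$ are projective and birational. By weak factorization \cite{AKMW}, they are joined by smooth blow-ups and blow-downs through projective varieties. Spread all these steps out over $\mathsf P$, and apply Proposition~\ref{prop:step} to each.
\end{proof}

\section{The Fano Orbifold}\label{sec:host}

\subsection{Construction}

Let $\mathsf T$ be a smooth projective toric variety whose fan refines the normal fans of the convex hulls of the $\Delta_j$. Let $D_i$ be its toric divisors. Each $f_j$ defines a general member $Z_j$ of a base point free linear system on $\mathsf T$. So $\sum Z_j+\sum D_i$ has simple normal crossings, and $Y=\bigcap Z_j$ is a smooth threefold birational to $X$.

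Choose positive integers $a_i$ such that $\sum a_iD_i$ is ample. Put $r_i=n/a_i$, where $n$ is divisible by all the $a_i$ and is large enough that
\begin{equation}\label{eq:r}
r_i>d_X\quad\text{for all }i .
\end{equation}
Let $W_j$ be the blow-up of $\mathsf T\times\PP^1$ along $Z_j\times\{0\}$. Let $\mathsf E_j$ be its exceptional divisor, let $\mathsf F_j=\mathsf T\times\{\infty\}$, and let $\Sigma_j\sim\mathsf F_j-\mathsf E_j$ be the strict transform of $\mathsf T\times\{0\}$. The map $W_j\to\mathsf T$ is a conic bundle, with local equation $x_jy_j=f_j$ at the nodes of its fibers. By transversality, $W_1\times_{\mathsf T}\dots\times_{\mathsf T}W_c$ is smooth, and the pullback of $\sum D_i+\sum\Sigma_j$ has simple normal crossings.

Let $W$ be the root stack of this fiber product, of order $r_i$ along $D_i$ and of order $m$ along each $\Sigma_j$. The diagonal action of $\CC^*$ on the factors $\PP^1$ lifts to $W$. The locus where all $x_j$ and $y_j$ vanish is a fixed component $\cY$. It misses the $\Sigma_j$, and it is the root stack of $Y$ of order $r_i$ along $D_i$. The isotropy groups act trivially on its normal bundle.

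\begin{lemma}\label{lem:fano}
For $m$ large, $-K_W$ is ample.
\end{lemma}

\begin{proof}
We have $-K_{W_j/\mathsf T}=\mathsf F_j+\Sigma_j$. Therefore
\[
-K_W=\frac1n\sum_ia_iD_i+\sum_j\mathsf F_j+\frac1m\sum_j(\mathsf F_j-\mathsf E_j).
\]
The first two sums together are the pullback of an ample class on $\mathsf T\times(\PP^1)^c$. The third is relatively ample over that variety.
\end{proof}

Fix such an $m$. Let $\xi_i\in H^*_{\CR}(W)$ be the fundamental class of the twisted sector of age $1/r_i$ over $D_i$.

\begin{lemma}\label{lem:generate}
The restrictions of the $\xi_i$ generate $H^*_{\CR}(\cY)^\Gamma$ under the Chen--Ruan product. Every invariant divisor class on $\cY$ extends to an invariant divisor class on $W$.
\end{lemma}

\begin{proof}
The sectors of $\cY$ are indexed by tuples $(k_i)$ with $0\le k_i<r_i$. Such a sector has coarse space $Y\cap D_I$, where $D_I=\bigcap_{k_i\ne0}D_i$. The universal intersection $Y\cap D_I$, over the product of our linear systems, is a fiber product of projective bundles over $D_I$. By the invariant cycle theorem \cite[Th\'eor\`eme~4.1.1]{De}, every monodromy-invariant class on $Y\cap D_I$ is restricted from $D_I$. So it is a polynomial in the toric divisors. Finally, up to nonzero constants, $\prod\xi_i^{k_i}$ is the fundamental class of the sector, and $\xi_i^{r_i}=D_i$.
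\end{proof}

\subsection{Classes of Small Age}

Let $A=V^\Gamma$ be the invariant part of the complex state space of $\Omega^W$. Let $A'\subset A$ be the span of the classes of degree less than one, and choose a complement $A''$. Write $\theta=\theta'+\theta''$ accordingly. Let $\Omega^0$ be the restriction of $\Omega^W$ to $\theta''=0$.

\begin{lemma}\label{lem:poly}
The theory $\Omega^0$ is defined over a finitely generated field, and it is rigid.
\end{lemma}

\begin{proof}
Each insertion from $A'$ raises the virtual dimension by more than it raises the degree of the integrand. By Lemma~\ref{lem:fano}, each class of $\Omega^0$ is therefore a polynomial in $Q$ and $\theta'$. A derivation of $\KK$ acts on such polynomials as a linear combination of derivatives in $\theta'$ and logarithmic derivatives in $Q$. By the divisor equation, it acts on $\Omega^0$ as $\nabla_a$ for some $a\in A\otimes\KK$. Now apply \eqref{eq:nabla}.
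\end{proof}

\begin{proposition}\label{prop:small}
The theory $\Omega^0$ has a factor in $\sC$.
\end{proposition}

\begin{proof}
Let $k$ be an algebraic closure of $\Frac\CC[[Q,\theta']]$. Put $\cO=k[[\theta'']]$, and embed it in $\KK$. The derivations $\nabla_a$, for $a\in A$, extend to $\cO$.

By Theorem~\ref{thm:bir} and Proposition~\ref{prop:loc}, $\Omega^W$ has a factor in $\sC$ at an idempotent $e\in A\otimes\KK$ with $e\star e_\cY=e$. Let $\tilde e$ be the primitive idempotent of $A\otimes\cO$ with $e\star\tilde e=e$. Then $B=\tilde e\star(A\otimes\cO)$ is a complete local ring, free over $\cO$, and it is a quotient of $e_\cY\star(A\otimes\cO)$. By Lemma~\ref{lem:generate} and Nakayama's lemma over $\CC[[Q,\theta]]$, the $\xi_i$ generate $B$ as an $\cO$-algebra.

\emph{Step 1: $e=\tilde e$.} Give $\cO[p_a]$, where $a$ runs over bases of $A'$ and $A''$, the Poisson bracket with $\{p_a,\phi\}=\nabla_a\phi$ for $\phi\in\cO$. Let $I$ be the kernel of the surjection $\cO[p_a]\to A\otimes\cO$ with $p_a\mapsto a$. The ideal $I$ is closed under the bracket (cf.\ \cite{HMT}). Indeed, the operators $z\nabla_a+a\star$ on $A\otimes\cO[z]$ commute. If two polynomials in these operators vanish modulo $z$, then their commutator vanishes modulo $z^2$.

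So the bracket with an element of $I$ is a derivation of $A\otimes\cO$, and hence of its factor $B$. For a basis vector $a$ of $A''$, choose a polynomial $\phi_a$ in the variables from $A'$ that has the same image in $B$ as $p_a$. Choose also a lift $\varepsilon\in\cO[p]$ of $\tilde e$. Then $\varepsilon(p_a-\phi_a)\in I$. The resulting derivation of $B$ sends the coordinate of $\theta''$ dual to $a$ to $1$, and kills the other coordinates of $\theta''$.

In characteristic zero, derivations descend to $B_{\mathrm{red}}$. By Zariski's lemma \cite[Lemma~4]{Za}, a complete local $\mathbb Q$-algebra with a derivation taking a nonunit $y$ to $1$ is a power series ring in $y$. Applying this repeatedly, we see that $B_{\mathrm{red}}/(\theta'')$ is reduced, and so equals $k$. Hence $B_{\mathrm{red}}=\cO$, and $B\otimes\KK$ is local. Thus $e=\tilde e$, and $B$ has rank $d_X$.

\emph{Step 2: $A'\otimes k$ maps onto $B/(\theta'')$.} This algebra has dimension $d_X$, so it is spanned by products of fewer than $d_X$ of the $\xi_i$. By \eqref{eq:r}, the degrees in such a product add up to less than one. The variables $Q$ and $\theta'$ and the equivariant parameter all have positive degree. So the quantum product of $\Omega^0$ does not raise the degree, and these products lie in $A'\otimes k$.

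\emph{Step 3.} By Step~1 and Lemma~\ref{lem:factor}(2), $\Omega^W$ has a factor at $e$ over $\cO$. Setting $\theta''=0$ gives a factor $\Omega'$ of $\Omega^0$ over $k$. Let $\vartheta\in A$ be a new formal parameter. By Lemma~\ref{lem:shift}, $\Omega^0_\vartheta$ has a factor which is a convergent rescaling of $\Omega'_{\sigma(\vartheta)}$, where $\sigma(\vartheta)=e\star\vartheta+O(\vartheta^2)$.

By Step~2, both $\sigma$ and its restriction to $\vartheta'\in A'$ are formal submersions. So $\Omega'_{\sigma(\vartheta)}$ and $\Omega'_{\sigma(\vartheta')}$ both arise from the universal shift $\Omega'_\sigma$ by embeddings of $k[[\sigma]]$.

Now $\Omega^0_\vartheta$ arises from $\Omega^W$ by the Taylor expansion $\cO\hookrightarrow k[[\vartheta]]$. By Lemmas~\ref{lem:factor}(1) and~\ref{lem:rescale}, $\Omega'_\sigma$ lies in $\sC$. Hence $\Omega^0_{\vartheta'}$ has a factor in $\sC$. But $\Omega^0_{\vartheta'}$ arises from $\Omega^0$ by the Taylor expansion $k\hookrightarrow k[[\vartheta']]$.
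\end{proof}

\begin{corollary}\label{cor:rigid}
The theory $\Omega^X$ is rigid, and some member of $\sC$ is defined over a finitely generated field.
\end{corollary}

\begin{proof}
Combine Proposition~\ref{prop:small} with Lemmas~\ref{lem:poly}, \ref{lem:rigid-factor} and~\ref{lem:factor}(2).
\end{proof}

\section{The Feynman Rule}\label{sec:rule}

\subsection{Reduction to the BCOV Vertices}

Let $\cA$ now be the potential of $\Omega^X$. Put $e_0=z\one$, so that $L$ is the part of $H^*_{\CR}(X)[z]$ of degree one. A correlator of $\Omega^X$ vanishes unless its insertions have average degree one.

Write $\bq\in L$ as $x+ye_0$ with $x\in H^2_{\CR}(X)$, and set $\Psi=-y\,\cA|_L$. By the dilaton equation,
\[
\log\Psi=\sum_{g,n}\frac{\hbar^{g-1}}{n!}C_{g,n}(\bq+e_0,\dots,\bq+e_0).
\]
The factor $-y$ produces the $-1$ in $\chi/24-1$.

\begin{lemma}\label{lem:minus-one}
Let $r\in\End(V)[z]$ be infinitesimally symplectic and of degree zero. Let $S$ be the component in $\operatorname{Sym}^2L$ of the bivector $E$ in \eqref{eq:rhat}. Then
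\[
-y\,(\widehat r\cA)|_L=\Big(-\partial_{r\bq}+\frac\hbar2\partial_S^2+\text{scalar}\Big)\Psi .
\]
\end{lemma}

\begin{proof}
The bivector $E$ has total degree two. Its part of bidegree $(\frac32,\frac32)$ contributes nothing on $L$, by homogeneity. The rest is $S+\one\otimes b+b\otimes\one$, where $b=b_0+zb'$ with $b_0\in H^4_{\CR}(X)$ and $b'\in L$. In the identity \eqref{eq:rhat} that defines $E$, compare the terms whose first factor is $z\one$. This gives
\[
b'=-S(dy),\qquad \eta(b_0,x)=dy(rx).
\]
Differentiate the string equation along $b$ and restrict to $L$. We get
\[
\hbar y\,\partial_\one\partial_b\cA=-\hbar\,\partial_{b'}\cA-\eta(b_0,x)\cA=\big(\hbar\,\partial_{S(dy)}-dy(rx)\big)\cA .
\]
The operator on the right is the commutator of $-\partial_{r\bq}+\frac\hbar2\partial_S^2$ with $y$, up to a scalar multiple of $y$. The lemma follows.
\end{proof}

Let $\mathfrak g$ be the Lie algebra of $G$.

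\begin{proposition}\label{prop:tangent}
The field $\FF$ is finitely generated. For every derivation $\delta$ of $\KK$, there are $a\in\cH^2\otimes\KK$ and $\zeta\in\mathfrak g\otimes\KK$ such that
\begin{equation}\label{eq:tangent}
\delta C=\nabla_aC+\zeta C .
\end{equation}
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:rigid}, $\cA=\widehat R\cA_1$, where $\cA_1$ is defined over a finitely generated field. Write $R=R_+R_-$, where $R_-=\exp(r_1z+r_2z^2+r_3z^3)R(0)$ and $R_+\equiv1$ modulo $z^4$. Then $\widehat R_+^{-1}\cA=\widehat R_-\cA_1$ is also defined over a finitely generated field. Every homogeneous component of $\log R_+$ has positive degree. So by dimension, $R_+$ does not change correlators with insertions in $L$. This proves the first statement.

By Corollary~\ref{cor:rigid} again, $\delta\cA=(\widehat r+\text{scalar})\cA$, where $\delta$ acts on coefficients. Since $\cA$ and $\delta\cA$ are homogeneous, we may replace $r$ by its part of degree zero. Let $r_{-1}/z$ be its polar term, and put $a=r_{-1}(\one)\in\cH^2\otimes\KK$.

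Subtracting \eqref{eq:nabla}, we obtain an equation of the same form for $(\delta-\nabla_a)\cA$, now with $r_{-1}(\one)=0$. Take its genus-zero part at $\bq=q_0-z\one$. The only term quadratic in $q_0$ is a multiple of $\eta(r_{-1}q_0,q_0)$. Hence $r_{-1}=0$, and Lemma~\ref{lem:minus-one} applies.

The operator $\frac\hbar2\partial_S^2$ generates the graph sum in \eqref{eq:feynman}. The restriction $r|_L$ is a scalar plus an endomorphism that kills $e_0$. The endomorphism generates the action of $J$. By the dilaton equation, the scalar generates the action of $\varpi$. This proves \eqref{eq:tangent}.
\end{proof}

\subsection{Proofs of the Main Results}

Recall that the transcendence degree of the field generated by a collection $f$ of elements of $\KK$ is the dimension of the $\KK$-vector space $\{\delta f\}$, where $\delta$ runs over all derivations.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
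Part (1) is immediate from Proposition~\ref{prop:tangent}.

For (2), let $d=\dim\mathfrak gC$. Choose $d$ components $c_1,\dots,c_d$ such that the morphism $G\to\mathbb A^d$ given by $\gamma\mapsto(c_j(\gamma C))$ is smooth at the identity. This morphism is defined over $\FF$. The image of its smooth locus is open and dense, so it contains a point with complex coordinates. Let $\gamma$ be a point of the smooth locus above it, defined over a finite extension of $\FF$. Put $f=\gamma C$. The field $K$ generated by $f$ is contained in $\FF(\gamma)$, so it is finitely generated.

By \eqref{eq:tangent}, every $\delta f$ lies in
\[
\gamma_*\nabla_{\cH^2}C+\mathfrak gf,
\]
which has dimension at most $\rho+d$. The functionals $c_1,\dots,c_d$ are independent on $\mathfrak gf$. They vanish on $\delta f$, because $c_j(f)\in\CC$. Hence the $\delta f$ span a space of dimension at most $\rho$.
\end{proof}

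\begin{proof}[Proof of Corollary~\ref{cor:hae}]
Put $P_{g,n}=\sum_{\mathsf G}\Cont_{\mathsf G}(f,S)/|\Aut\mathsf G|$ with $S$ indeterminate. A stable graph has at most $3g-3+n$ edges. Differentiating in $S$ cuts one edge, which gives the stated equation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:genus0}]
The graph of $d(\cF_0|_L)$ is a formal cone in $L\oplus L^*$, with coordinates $(\bq,p)$. Up to a linear transformation, it is the cone over the Taylor expansion of the period vector. By nondegeneracy and the Wronskian criterion, it lies on no quadric over $\KK$.

The genus-zero part of $\nabla_aC+\zeta C$ is the restriction to this cone of
\[
-y\,p(a)-\tfrac12C_{0,3}(a,x,x)+p(\zeta_0\bq)+\tfrac12S(p,p).
\]
Here $\zeta$ corresponds to a bivector $S$ and an endomorphism $\zeta_0$ of $L$ that has $e_0$ as an eigenvector. This quadratic form is nonzero unless $a=0$ and $\zeta=0$. So the pair $(a,\zeta)$ is determined by its effect in genus zero.

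In particular, $a\mapsto\nabla_af$ is injective, and $K$ has transcendence degree $\rho$. Now let $\gamma'$ and $K'$ be as in the statement. We may assume that they lie in $\KK$. If $\delta$ vanishes on $K'$, then $\delta(\gamma'C)=\gamma'_*(\nabla_aC+\zeta C)$ for some $(a,\zeta)$, and this vanishes in genus zero. Hence it vanishes in all genera. So $\gamma'C$ is algebraic over $K'$. Its components lie in the finitely generated field $\FF(\gamma')$, so they generate a finite extension of $K'$. The statement about $\FF$ is the case $\gamma'=1$.
\end{proof}

\section{Examples}\label{sec:ex}

Theorem~\ref{thm:main} applies to every target studied in \cite{JSZ}, along all admissible classes of Chen--Ruan degree two.

\subsection{$X_7$ in $\PP(1,1,1,1,3)$}

Here $h=\rho=2$. Let $s$ and $t$ be the coordinates dual to $H$ and $\one_{1/3}$, and put $Q=e^{s/3}$. By \cite[Section~6.1]{JSZ},
\[
F_0=\frac7{18}s^3+\Phi(Q,t),\qquad \Phi(0,t)=\frac{t^3}{18}-\frac{t^6}{19440}+\cdots,
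\]
and the coefficient of $Qt$ in $\Phi$ is $28$.

We check that $X_7$ is nondegenerate. Differentiation in $s$ at fixed $Q$ acts on the six periods, with one Jordan block of size four and two of size one. It preserves the space of quadratic relations. So if there is a relation, there is one in its kernel. The kernel on quadratic forms in the periods has dimension seven, and a basis evaluates to
\[
1,\quad t,\quad t^2,\quad t\,\partial_t\Phi,\quad(\partial_t\Phi)^2,\quad\partial_t\Phi-\frac{t^2}6,\quad Q\partial_Q\Phi .
\]
At $Q=0$, the first six have orders $0,1,\dots,5$ in $t$. The last vanishes at $Q=0$ and is not zero. So the seven series are linearly independent.

Hence Theorem~\ref{thm:genus0} applies. The potentials $F_g$ of $X_7$, for all $g\ge2$, lie in a single finite extension of the differential field generated by the genus-zero Yukawa couplings computed in \cite{JSZ}. This field has transcendence degree at most $15$.

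\subsection{$X_{4,4}$ in $\PP(1,1,1,1,1,3)$}

Again $h=\rho=2$. By \cite[Section~6.2]{JSZ}, the series $\Phi(0,t)$ is the same as for $X_7$, and the coefficient of $Qt$ is $16$. So the same argument and conclusion apply.

\subsection{$X_{24}$ in $\PP(1,4,4,6,9)$}

By \cite[Section~6.4]{JSZ}, we have $\rho=8$ and $h=13$. The difference comes from the six points with isotropy $\mu_4$, which the monodromy permutes transitively. The ambiguities are rational functions on a variety of dimension at most eight. The propagator is a bivector on the full $14$-dimensional space $L$, so the classes that are not admissible may occur on the edges of \eqref{eq:feynman}.

\begin{thebibliography}{99}

\bibitem{AGV} D.~Abramovich, T.~Graber and A.~Vistoli, \emph{Gromov--Witten theory of Deligne--Mumford stacks}, Amer. J. Math. 130 (2008).

\bibitem{AKMW} D.~Abramovich, K.~Karu, K.~Matsuki and J.~W{\l}odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. 15 (2002).

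\bibitem{AL} M.~Alim and J.~D.~L\"ange, \emph{Polynomial structure of the (open) topological string partition function}, arXiv:0708.2886.

\bibitem{AMSY} M.~Alim, H.~Movasati, E.~Scheidegger and S.-T.~Yau, \emph{Gauss--Manin connection in disguise: Calabi--Yau threefolds}, arXiv:1410.1889.

\bibitem{Be} D.~Bergh, \emph{Functorial destackification of tame stacks with abelian stabilisers}, Compos. Math. 153 (2017).

\bibitem{BR} D.~Bergh and D.~Rydh, \emph{Functorial destackification and weak factorization of orbifolds}, arXiv:1905.00872.

\bibitem{BCOV} M.~Bershadsky, S.~Cecotti, H.~Ooguri and C.~Vafa, \emph{Kodaira--Spencer theory of gravity and exact results for quantum string amplitudes}, Comm. Math. Phys. 165 (1994).

\bibitem{CGL1} H.-L.~Chang, S.~Guo and J.~Li, \emph{Polynomial structure of Gromov--Witten potential of quintic $3$-folds}, Ann. of Math. 194 (2021).

\bibitem{CGL2} H.-L.~Chang, S.~Guo and J.~Li, \emph{BCOV's Feynman rule of quintic $3$-folds}, arXiv:1810.00394.

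\bibitem{CG} T.~Coates and A.~Givental, \emph{Quantum Riemann--Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007).

\bibitem{CGT} T.~Coates, A.~Givental and H.-H.~Tseng, \emph{Virasoro constraints for toric bundles}, arXiv:1508.06282.

\bibitem{CI} T.~Coates and H.~Iritani, \emph{A Fock sheaf for Givental quantization}, Kyoto J. Math. 58 (2018).

\bibitem{De} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem{FLYZ} B.~Fang, C.-C.~M.~Liu, S.~Yu and Z.~Zong, \emph{Topological recursion, crepant transformation conjecture, and holomorphic anomaly equations}, arXiv:2612.45979.

\bibitem{Gi} A.~Givental, \emph{Gromov--Witten invariants and quantization of quadratic Hamiltonians}, Mosc. Math. J. 1 (2001).

\bibitem{GP} T.~Graber and R.~Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).

\bibitem{GJR} S.~Guo, F.~Janda and Y.~Ruan, \emph{Structure of higher genus Gromov--Witten invariants of quintic $3$-folds}, arXiv:1812.11908.

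\bibitem{HMT} C.~Hertling, Yu.~Manin and C.~Teleman, \emph{An update on semisimple quantum cohomology and $F$-manifolds}, Proc. Steklov Inst. Math. 264 (2009).

\bibitem{Ir} H.~Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.

\bibitem{JSZ} F.~Janda, N.~Sultani and Y.~Zhou, \emph{Gromov--Witten invariants of non-convex complete intersections in weighted projective stacks}, arXiv preprint (2024).

\bibitem{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev and T.~Y.~Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

\bibitem{KKLL} Y.-H.~Kiem, I.-K.~Kim, H.~Lee and K.-S.~Lee, \emph{All complete intersection varieties are Fano visitors}, Adv. Math. 311 (2017).

\bibitem{KM} M.~Kontsevich and Yu.~Manin, \emph{Relations between the correlators of the topological sigma-model coupled to gravity}, Comm. Math. Phys. 196 (1998).

\bibitem{Lei} P.~Lei, \emph{Higher-genus Gromov--Witten theory of one-parameter Calabi--Yau threefolds I, II}, arXiv preprints (2024).

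\bibitem{Liu} C.-C.~M.~Liu, \emph{Localization in Gromov--Witten theory and orbifold Gromov--Witten theory}, arXiv:1107.4712.

\bibitem{PPZ} R.~Pandharipande, A.~Pixton and D.~Zvonkine, \emph{Relations on $\Mbar_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. 28 (2015).

\bibitem{Ts} H.-H.~Tseng, \emph{Orbifold quantum Riemann--Roch, Lefschetz and Serre}, Geom. Topol. 14 (2010).

\bibitem{YY} S.~Yamaguchi and S.-T.~Yau, \emph{Topological string partition functions as polynomials}, arXiv:hep-th/0406078.

\bibitem{Za} O.~Zariski, \emph{Studies in equisingularity I}, Amer. J. Math. 87 (1965).

\bibitem{Fermat} \emph{The all-genus LG/CY correspondence for Fermat hypersurfaces and diagonal quotients}, arXiv:2612.35375.

\end{thebibliography}

\end{document}
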